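\documentclass{amsart}
\usepackage{amssymb}

\newcommand\defn[1]{{\bf #1}}
\newcommand{\inv}{^{-1}}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\wS}{\widetilde S}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hom}{Hom}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
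\numberwithin{equation}{section}

\title{A uniform bound for the number of 4-dimensional log flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  For every 4-dimensional klt pair we give a number $N$ such that each
  sequence of flips and divisorial contractions starting from the pair
  has at most $N$ terms. No positivity is assumed, the boundary may have
  real coefficients, the program may be relative, and arbitrary flops may
  be inserted between the steps. The bound is explicit, and is quadratic
  in the Betti numbers of the strata of a log resolution. In any
  dimension, the same formula bounds the number of steps that are not
  isomorphisms in codimension two.
\end{abstract}
\maketitle

Consider a sequence of birational maps
\begin{equation}\label{eq:seq}
  (X,D)=(X^0,D^0)\dra (X^1,D^1)\dra (X^2,D^2)\dra\dots \tag{$*$}
\end{equation}
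over a quasi-projective complex variety $Z$, in which
\begin{enumerate}
\item the $(X^i,D^i)$ are klt pairs of dimension $n\ge3$, projective over
  $Z$,
\item the coefficients of all the $D^i$ lie in a fixed finitely generated
  additive monoid $M\subset\bR_{\ge0}$,
\item each map is either a step of the Minimal Model Program, such as a
  flip or a divisorial contraction, or a crepant map, such as a flop.
\end{enumerate}
If the $D^i$ are the birational transforms of $D$, then (2) holds for the
monoid generated by the coefficients of $D$.

We bound the number of steps in \eqref{eq:seq} in terms of the first pair.
Let $\ell$ be the number of elements of $M$ in $[0,2)$, and let
$\epsilon\in(0,1]$ be a lower bound for the log discrepancies of $(X,D)$.
If $X$ is projective, take a log resolution $W$ of $(X,D)$ and put
$$\tau=b_4(W)+\sum_R\big(1+b_2(R)\big),$$
where $R$ runs over $W$ and the strata of its normal crossing divisor.
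(Section~\ref{sec:termination} defines $\tau$ over any base.)
Our main result, Theorem~\ref{thm:main}, says that \emph{for $n\le4$ the
sequence \eqref{eq:seq} contains at most
$$18\,\ell\,\tau^2\epsilon^{-2n}$$
steps, and for any $n$ it contains at most this many steps that are not
isomorphisms in codimension~2.} For example, if $n=4$ and $r(K_X+D)$ is
Cartier, then no Minimal Model Program for $(X,D)$ has more than
$36\,r^9\tau^2$ steps.

Alexeev, Hacon and Kawamata \cite{AHK} proved that 4-dimensional klt flips
terminate if $-(K_X+D)$ is numerically equivalent to an effective divisor.
The terminal and canonical cases had been treated in \cite{KMM,Fujino}.
Termination for effective $K_X+D$ is due to Birkar \cite{Birkar}, and for
pseudo-effective $K_X+D$ to Moraga \cite{Moraga} and Chen--Tsakanikas
\cite{CT}. The closest work to ours is the preprint \cite{OpenAI}, which
proves termination for all projective lc fourfolds with rational boundary.
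These theorems exclude an infinite sequence of flips. That does not bound
the lengths of the finite ones, because a model may have infinitely many
negative extremal rays. Nor does it allow flops between the flips.

For pairs with big boundary, bounded length was proved by Han, Liu and
Zhuang \cite{HLZ} in dimension four and by Hashizume \cite{Hashizume} in
all dimensions. Hu and Huang \cite{HH} extend this, among other cases, to
pairs with $-(K_X+D)$ big. Explicit bounds for terminal fourfolds and klt
threefolds are also given in \cite{HLZ}. We know of no earlier bound for
general klt fourfolds, even under the hypothesis of \cite{AHK}. Some
dependence on $D$ is to be expected: on a fixed variety the number of flips
can be unbounded as $D$ varies, even with $\epsilon=1/2$
\cite[Example~6.5]{HH}.

Section~\ref{sec:prelim} collects facts on discrepancies and sets up
the numbers which replace Betti numbers over a base.

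The main work is in Section~\ref{sec:counting}. We use a weighted
\emph{difficulty}, in the tradition of \cite{Sho85,Sho04,AHK}, normalized
by virtual Betti numbers in the manner of Batyrev's stringy invariants
\cite{Batyrev}. Two ideas come from \cite{OpenAI}. One is to use step
functions as weights. The other is to pay for the branches of exceptional
divisors with valuations found on small models of \'etale neighborhoods;
Lemmas~\ref{lem:topology} and \ref{lem:adapted}(2) are versions of that
argument. The main new point is Theorem~\ref{thm:monotone}. The difficulty
of \cite{AHK} decreases only after an unspecified number of flips, when the
coefficients on the terminalization have stopped crossing the jumps of the
weight. We control the change of the difficulty at \emph{every} step. To do
so we replace the terminalization by the model which extracts only those
divisors that cross a jump at the given step.

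Section~\ref{sec:termination} derives the bound, and
Section~\ref{sec:consequences} gives some consequences. We do not prove
termination in dimension five or more.

\section{Preliminaries}
\label{sec:prelim}

All varieties are complex and quasi-projective. Our terminology follows
\cite{KM}. A \defn{valuation} will mean $v=q\ord_F$, where $F$ is a prime
divisor over $X$ and $q$ is a positive integer. It matters that $q>1$ is
allowed. The \defn{log discrepancy} of $v$ is
$A(v)=A_{X,D}(v)=q\,(1+a(F,X,D))$, and we write $A(F)$ for $A(\ord_F)$. If
one pair is the crepant pullback of another under a finite or an \'etale
morphism, then a valuation upstairs and its restriction have the same log
discrepancy \cite[proof of 5.20]{KM}.

Let $W\to X$ be a birational morphism with $W$ smooth, and suppose that the
crepant pullback of $D$ is supported on a simple normal crossing divisor
$E=\sum E_j$. For $v$ with a center on $W$ we have
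\begin{equation}\label{eq:snc}
  A(v)=\sum_j A(E_j)\,v(E_j)+A_{W,E}(v).
\end{equation}
The last term is a nonnegative integer. It is at least the codimension of
the center minus the number of $E_j$ containing the center. It vanishes
exactly when $v$ is \defn{monomial}, that is, given by positive integral
weights on the $E_j$ through a stratum of $E$.

A klt pair has finitely many exceptional divisors with $A\le1$. For any set
of them there is a projective birational morphism $Y\to X$, with $Y$
$\bQ$-factorial, which extracts exactly that set \cite[1.4.3]{BCHM}. The
crepant pullback $(Y,B)$ is then a klt pair. The full set gives a
\defn{terminalization}, and the empty set a small $\bQ$-factorialization.

A variety is of \defn{klt type} if it carries a klt pair. It then has
rational singularities \cite[5.22]{KM}. Away from a closed subset of
codimension $\ge3$, it is \'etale locally the quotient of a smooth variety
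by a finite group acting freely in codimension~1 (\cite[9.3]{GKKP} and
\cite[2.6]{Artin}). On that open set it is $\bQ$-factorial and is a
rational homology manifold.

A birational map $(X,D)\dra(X',D')$ over $Z$ is \defn{crepant} if the two
log discrepancy functions $A$ and $A'$ are equal. It is a \defn{step} if it
comes from a diagram
$X\overset{\psi}{\longrightarrow}T\overset{\psi'}{\longleftarrow}X'$
of birational morphisms of normal varieties projective over $Z$, where
\begin{enumerate}
\item $\psi$ is not an isomorphism, and $\psi'$ is small (possibly an
  isomorphism),
\item $D'$ is the birational transform of $D$,
\item $-(K_X+D)$ and $K_{X'}+D'$ are ample over $T$.
\end{enumerate}
Then $T$ is of klt type, as one sees by adding to $D$ a general effective
divisor $\bR$-linearly equivalent to $-(K_X+D)$ over $T$. Let
$\Sigma\subset T$ be the set over which $\psi$ or $\psi'$ is not an
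isomorphism. It has codimension $\ge2$. Put $L=\psi\inv\Sigma$ and
$L'=(\psi')\inv\Sigma$; for a flip these are the flipping and the flipped
locus. The step is an \defn{isomorphism in codimension 2} if $L$ and $L'$
both have codimension $\ge3$.

\begin{lemma}\label{lem:step}
  For a step the following hold.
  \begin{enumerate}
  \item $A(v)\le A'(v)$ for all $v$, with strict inequality exactly when
    the center of $v$ on $T$ lies in $\Sigma$.
  \item $\dim L+\dim L'\ge n-1$. So for $n\le4$ no step is an isomorphism
    in codimension~2.
  \item Let $Y\to X$ be projective and birational, with $Y$
    $\bQ$-factorial, and let $S_j$ be distinct prime divisors on $Y$. Then
    $$A'(v)-A(v)\ge\sum_j\big(A'(S_j)-A(S_j)\big)\,v(S_j).$$
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (1) is \cite[3.38]{KM}, whose proof applies to $\bR$-divisors. On a
  model dominating $X$ and $X'$, let $\Phi$ be the pullback of $K_X+D$
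  minus that of $K_{X'}+D'$. Then $v(\Phi)=A'(v)-A(v)$, and $-\Phi$ is nef
  over $T$. On the normalized graph, $\Phi$ is nonzero and its support maps
  finitely to $L\times L'$, which gives (2). For (3), take a model with a
  morphism $p$ to $Y$. The negativity lemma \cite[3.39]{KM} gives
  $\Phi\ge p^*p_*\Phi$, and $p_*\Phi\ge\sum(A'(S_j)-A(S_j))S_j$.
\end{proof}

Next we need virtual Betti numbers relative to $Z$. We use the derived
category of algebraic mixed Hodge modules \cite[\S4]{Saito}. It has the six
operations. The functors $f_!$ and $f^*$ preserve the condition ``weights
$\le0$'', proper direct images preserve purity, and the decomposition
theorem holds. A \defn{variation} on a smooth variety will mean an object
whose underlying complex is a local system in degree $0$.

\begin{definition}
  Let $\pi:V\to Z$ be a morphism, with $V$ possibly reducible, and let
  $\cK$ be a complex of mixed Hodge modules on $V$. Put
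  $$h^{i,k}(V,\cK)=\sum_{Q}
  \big[\,{}^p\!H^{i-\dim Q}(\pi_!\cK):IC_Q(\dim Q-k)\,\big].$$
  Here $Q$ runs over the irreducible closed subsets of $Z$, and the bracket
  is the multiplicity in a composition series. Put
  $\beta_k(V)=\sum_i(-1)^ih^{i,k}(V,\bQ)$.
\end{definition}

If $Z$ is a point, then $h^{i,k}(V,\cK)$ is just the multiplicity of
$\bQ(-k)$ in $H^i_c(V,\cK)$. A reader interested only in projective
varieties may keep to this case. For a distinguished triangle and a fixed
$k$, the numbers $h^{i,k}$ behave like the dimensions in a long exact
sequence. In particular, $\beta_k$ is additive for stratifications. Also
$\beta_k(V\times\bG_m)=\beta_{k-1}(V)-\beta_k(V)$.

\begin{lemma}\label{lem:h}
  \begin{enumerate}
  \item If $\cK$ has weights $\le0$, then $h^{i,k}(V,\cK)=0$ for $i<2k$. If
    $\pi$ is proper and $\cK$ is pure of weight $0$, then it vanishes for
    all $i\ne2k$.
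  \item Let $\cL$ be a variation on a smooth connected $V$ of dimension
    $e$. Then $h^{i,k}(V,\cL)=0$ for $i>2e$, and $h^{2e,k}(V,\cL)$ is at
    most the multiplicity of $\bQ(e-k)$ in $\cL$, with equality if $\cL$ is
    simple.
  \item If $\dim V\le e$, then $\beta_e(V)$ is the number of
    $e$-dimensional irreducible components of $V$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (1) holds because $IC_Q(\dim Q-k)$ has weight $2k-\dim Q$.

  In (2) we may assume that $\cL$ is simple. Stratify $Z$ by smooth
  connected affine subvarieties $\iota:Q^\circ\to Z$ on which the sheaves
  $R^m\pi_!\cL$ are variations. Then $\pi_!\cL$ is an iterated extension of
  the objects $\iota_!\iota^*R^m\pi_!\cL[-m]$. Such an object sits in
  perverse degree $m+\dim Q^\circ$, so it contributes only to
  $i\le m+2\dim Q^\circ\le 2e$. For $i=2e$, the stratum $Q^\circ$ must be
  dense in $\overline{\pi(V)}$, the set $Q$ must be its closure, and
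  $m=2(e-\dim Q)$. We may assume that $\pi$ is smooth over this stratum.
  There $R^m\pi_!\cL$ is pure, hence semisimple, and Poincar\'e duality
  gives
  $$\Hom\big(R^m\pi_!\cL,\bQ(\dim Q-k)\big)=\Hom\big(\cL,\bQ(e-k)\big).$$
  This proves (2). Part (3) follows from (1), (2) and additivity.
\end{proof}

For a normal variety $V$ write $\cI_V=IC_V[-\dim V]$, which is pure of
weight $0$, and form the triangle $\bQ_V\to\cI_V\to\cJ_V$. On a stratum of
codimension $c$, the complex $\cJ_V$ has weights $\le0$ and cohomology only
in degrees $1,\dots,c-1$. So by Lemma~\ref{lem:h} this stratum contributes
to $h^{i,k}(\,\cdot\,,\cJ_V)$ only when
\begin{equation}\label{eq:J}
  2k\le i\le 2\dim V-c-1 .
\end{equation}

\begin{lemma}\label{lem:normal}
  If $V$ is normal, of dimension $e$, and proper over $Z$, then
  $\beta_{e-1}(V)\ge0$.
\end{lemma}
\begin{proof}
  The complex $\cJ_V$ lives on strata with $c\ge2$. By \eqref{eq:J} and
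  purity, $\beta_{e-1}(V)=h^{2e-2,e-1}(V,\cI_V)$.
\end{proof}

For a klt pair put $\rho(X,D)=\beta_{n-1}(Y)\ge0$, where $Y$ is a
terminalization. The prime divisors on $Y$ are exactly those with $A\le1$.
Hence $\rho$ is well defined and is preserved by crepant maps. In a step it
drops by the number of $F$ with $A(F)\le1<A'(F)$. Since
$\beta_{n-1}(X)\ge0$, at most $\rho(X,D)$ exceptional divisors over $X$ have
$A\le1$.

Now let $Y$ be of klt type and of dimension $n$. For an irreducible
$C\subset Y$ of codimension $3$, let $\delta_C$ be the number of trivial
composition factors of the local system $\cH^2(\cI_Y)$ on a small dense
open subset of $C$. It vanishes for all but finitely many $C$. The complex
$\cJ_Y$ lives on strata with $c\ge3$. So for every locally closed
$R\subset Y$, Lemma~\ref{lem:h}(2) and \eqref{eq:J} give
\begin{equation}\label{eq:Jklt}
  h^{i,n-2}(R,\cJ_Y)=0\ \text{ for } i\ne2n-4,\qquad
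  h^{2n-4,n-2}(R,\cJ_Y)\le\sum_{C\subset\overline R}\delta_C .
\end{equation}

\begin{lemma}\label{lem:topology}
  Let $f:Y\to T$ be a birational morphism of $n$-dimensional varieties of
  klt type, projective over $Z$. Let $S$ be either $Y$ or a union of
  $f$-exceptional prime divisors. Then
  $\beta_{n-2}(S)+\sum_{C\subset S}\delta_C\ge0$.
\end{lemma}
\begin{proof}
  Write $h^i$ for $h^{i,n-2}$. By \eqref{eq:Jklt}, it is enough to show that
  $h^i(S,\cI_Y)=0$ for odd $i$. For $S=Y$ this is purity. If $S$ is a
  divisor, the only odd degree to consider is $2n-3$.

  Let $\Sigma\subset T$ be the set over which $f$ is not an isomorphism, and
  let $R=f\inv\Sigma\supset S$. We have $Rf_*\cI_Y=\cI_T\oplus\cK$, with
  $\cK$ pure of weight $0$ and supported on $\Sigma$. Hence
  $$h^{2n-3}(R,\cI_Y)=h^{2n-3}(\Sigma,\cI_T)+h^{2n-3}(T,\cK)=0.$$
  Indeed, the first term vanishes by \eqref{eq:Jklt} for $T$ and because
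  $\dim\Sigma\le n-2$, and the second vanishes by purity. Therefore
  $$h^{2n-3}(S,\cI_Y)\le h^{2n-2}(R\setminus S,\cI_Y)
  \le h^{2n-2}(R\setminus S,\bQ).$$
  The last number is zero by Lemma~\ref{lem:h}(2), since $\dim R\le n-1$
  and $\bQ\not\simeq\bQ(1)$.
\end{proof}

Let $S=\bigcup S_j$ be a reduced divisor on $Y$, and let $\wS_j$ be the
normalization of $S_j$. For an irreducible $V\subset Y$ of codimension $2$,
let $r_j(V)$ be the number of prime divisors of $\wS_j$ lying over $V$.
Choose dense open subsets $G_j\subset S_j\setminus\Sing S$, and let $V$ run
over the $(n-2)$-dimensional components of $S\setminus\bigcup G_j$. By
additivity,
\begin{equation}\label{eq:branches}
  \begin{aligned}
  \beta_{n-2}(G_j)&=\beta_{n-2}(\wS_j)-\sum_Vr_j(V),\\
  \beta_{n-2}(S)&=\sum_j\beta_{n-2}(\wS_j)
     +\sum_V\Big(1-\sum_jr_j(V)\Big).
  \end{aligned}
\end{equation}

Finally, recall that nonempty finite sets $P_1,\dots,P_r\subset\bR$ satisfy
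\begin{equation}\label{eq:sumset}
  \#(P_1+\dots+P_r)\ge1+\sum_i(\#P_i-1).
\end{equation}

\section{Counting across the jumps}
\label{sec:counting}

We count valuations with the two \defn{weights}
$$w^-(a)=\#\{\mu\in M:\mu<2-a\},\qquad w^+(a)=\#\{\mu\in M:\mu\le2-a\}.$$
They are nonincreasing functions of $a>0$, are bounded by $\ell$, and vanish
for $a>2$. The first will detect the flipped locus, and the second the
flipping locus. For $M=\frac1r\bZ_{\ge0}$, the function $w^-$ is the weight
used in \cite{OpenAI}. Below, $w$ stands for either weight, and the
\defn{summed weight} is the finite sum
$$\overline w(a)=\sum_{k\ge1}w(1+ka).$$

The sum $\sum_vw(A(v))$ is infinite. But apart from finitely many terms, it
is made of a few families, each indexed by the subvarieties of a given
dimension $k$ in some variety. We count each such family by $\beta_k$.

\begin{definition}
  A \defn{chart} for a klt pair $(X,D)$ is a birational morphism $U\to X$,
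  not necessarily proper, with $U$ smooth, together with a smooth divisor
  $G=\coprod G_j$ on $U$, such that
  \begin{enumerate}
  \item the crepant pullback of $D$ is supported on $G$, and
  \item every prime divisor over $X$ with $A\le1$ is a divisor on $U$.
  \end{enumerate}
  The \defn{standard valuations} of the chart are:
  \begin{enumerate}
  \item[(a)] $\ord_F$ and $2\ord_F$ for prime divisors $F$ of
    $U\setminus G$, with $A=1$ and $A=2$;
  \item[(b)] $\ord_V$ for irreducible $V\subset U\setminus G$ of
    codimension $2$, with $A=2$;
  \item[(c)] for a prime divisor $V$ of $G_j$ and $k\ge1$, the valuation
    with weights $(k,1)$ in parameters $(x,z)$ at the generic point of $V$,
    where $G_j=\{x=0\}$. It has $A=1+kA(G_j)$. Following \cite{AHK}, we call
    it the $k$-th \defn{echo}.
  \end{enumerate}
\end{definition}

To get a chart, take a log resolution containing all divisors with $A\le1$
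and remove the singular locus of its normal crossing divisor. In the same
way, any two pairs in \eqref{eq:seq} have a common chart.

\begin{definition}\label{def:difficulty}
  The \defn{difficulty} of $(X,D)$ for the weight $w$ is
  \begin{align*}
    d(X,D)={}&\sum_{v\ \mathrm{nonstandard}}w(A(v))
      +\sum_j\overline w(A(G_j))\,\beta_{n-2}(G_j)\\
    &+\big(w(1)+w(2)\big)\,\beta_{n-1}(U\setminus G)
      +w(2)\,\beta_{n-2}(U\setminus G).
  \end{align*}
  We write $d^-$ and $d^+$ when the weight has to be specified.
\end{definition}

\begin{lemma}\label{lem:well-defined}
  The difficulty is finite and does not depend on the chart. In particular,
  it is preserved by crepant maps.
\end{lemma}
\begin{proof}
  Embed $U$ in a smooth $W$, projective over $X$, so that
  $E=(W\setminus U)\cup\overline G$ is a simple normal crossing divisor and
  $W\setminus U$ is a divisor. The components of $W\setminus U$ have $A>1$.
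  By \eqref{eq:snc}, a valuation with $A\le2$ centered in $W\setminus U$ is
  monomial, and there are finitely many of these. A valuation with $A\le2$
  centered on $U\setminus G$ is of type (a) or (b). Suppose that $A(v)\le2$
  and $v$ is centered on $G_j$. Then $A_{U,G}(v)\le1$. If this number is
  $0$, then $v$ is one of finitely many multiples of $\ord_{G_j}$. If it is
  $1$, then the center has codimension $2$. Adding $\{z=0\}$ to $G$ shows
  that $v(z)=1$ and that $v$ is monomial in $(x,z)$, so $v$ is an echo. This
  proves finiteness.

  The following three operations on a chart do not change $d$.
  \begin{enumerate}
  \item Remove a closed set of codimension $\ge2$. Each of its components
    of codimension $2$ lowers one $\beta_{n-2}$ by $1$, and the standard
    valuations centered there become nonstandard. The two changes cancel.
  \item Remove a component $G_j$ with $A(G_j)>1$ from $U$. Its echos have
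    weight $0$.
  \item Add to $G$ a smooth prime divisor $F$ disjoint from $G$. Then
    $\beta_{n-1}(U\setminus G)$ drops by $1$, while $\ord_F$ and $2\ord_F$
    become nonstandard. The two terms containing $\beta_{n-2}(F)$ cancel
    because $\overline w(1)=w(2)$.
  \end{enumerate}
  Given two charts, use (2) to make them isomorphic in codimension $1$. Then
  use (1) to make the varieties equal and the union of the two divisors
  smooth, and finish with (3).
\end{proof}

The numbers $\beta_{n-2}(G_j)$ can be very negative. The next lemma supplies
the valuations which make up for this. Let $(Y,B=\sum b_jS_j)$ be a
$\bQ$-factorial klt pair, where $b_j=0$ is allowed. Suppose that we are
given integers $k_j\ge1$ with
$$u_j:=1-k_j(1-b_j)\ge0.$$
Call a valuation $v$ \defn{adapted} if there are integers $m_j\ge0$ with
$$v(S_j)=k_jm_j\quad\text{for all }j,\qquad A(v)=2-\sum m_ju_j .$$
Note that $m_j\ge1$ if the center of $v$ lies in $S_j$.

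\begin{lemma}\label{lem:adapted}
  \begin{enumerate}
  \item Every irreducible $V\subset Y$ of codimension $2$ is the center of
    an adapted valuation with $m_j\ge r_j(V)$ for all $j$.
  \item Every irreducible $C\subset Y$ of codimension $3$ is the center of
    at least $\delta_C$ adapted valuations.
  \end{enumerate}
\end{lemma}
\begin{proof}
  (1) Work \'etale locally at a general point of $V$. Take a finite cover by
  a smooth variety, \'etale in codimension $1$. On it, the preimage of $S_j$
  has a reduced equation $f_j$. Adjoin roots $y_j^{k_j}=f_j$. The resulting
  variety is normal, and the crepant pullback of $B$ is the effective
  divisor $\sum u_j\{y_j=0\}$. This is again a klt pair, so near a general
  point over $V$ we can take a second smooth cover, \'etale in
  codimension $1$. On it, let $V_1$ be a component of the preimage of $V$
  which dominates $V$, and put $m_j=\ord_{V_1}(y_j)$. The restriction of
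  $\ord_{V_1}$ to $\bC(Y)$ is adapted. The map between the strict
  localizations at the generic points of $V_1$ and $V$ is finite and
  surjective. So $\{y_j=0\}$ has at least $r_j(V)$ branches along $V_1$, and
  $m_j\ge r_j(V)$.

  (2) Let $\iota:Y_{\rm reg}\to Y$ be the inclusion, let
  $\cH=R^2\iota_*\bQ$, and let $g:W\to Y$ be a resolution which is an
  isomorphism over $Y_{\rm reg}$. Removing a closed set of codimension
  $\ge3$ does not change $IH^2$. On a rational homology manifold, neither
  does removing one of codimension $\ge2$. Hence $\cH=\cH^2(\cI_Y)$, and by
  the decomposition theorem $R^2g_*\bQ\to\cH$ is surjective. Shrink $Y$ so
  that $C$ is smooth and $\cH|_C$ is a local system. A Weil divisor on a
  variety \'etale over $Y$ defines a section of the pullback of $\cH$,
  through its Chern class on the smooth locus.

  Fix $y\in C$. Since $R^2g_*\cO_W=0$, each class in $H^2(g\inv(y),\bZ)$ is
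  the Chern class of an analytic line bundle near $g\inv(y)$. By GAGA, the
  Grothendieck existence theorem and Artin approximation \cite[3.5]{Artin},
  it is the class of an algebraic line bundle over an \'etale neighborhood
  of $y$. So there is an \'etale neighborhood $(Y_1,y_1)$ whose Weil
  divisors span $\cH_y$. Let $C_1$ be the component of the preimage of $C$
  through $y_1$. Then the pullback of $\cH$ to $C_1$ is constant, and its
  sections are spanned by Weil divisors. In particular, $\cH|_C$ has finite
  monodromy, and $\delta_C=\dim H^0(C,\cH)$.

  Let $\eta$ be the generic point of $C$. Over the henselization of
  $\cO_{Y,\eta}$, the local ring of $Y_1$ at the generic point of $C_1$
  splits off a finite \'etale factor. Spreading out, we get an \'etale map
  $Y_2\to Y$ under which the preimage $C_2$ of $C$ is isomorphic to a dense
  open subset of $C$, and an open $Y_3\subset Y_1\times_YY_2$, finite
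  \'etale over $Y_2$, in which the preimage of $C_2$ is a dense open subset
  of $C_1$. Pushforward of divisors from $Y_3$ to $Y_2$ induces the trace on
  sections of $\cH$, and the trace is surjective. Thus Weil divisors on
  $Y_2$ span $H^0(C_2,\cH)$, a space of dimension $\delta_C$.

  Let $Y'\to Y_2$ be a small $\bQ$-factorialization. Its fiber over $\eta$
  has dimension $\le1$. Suppose that the birational transform of a Weil
  divisor has degree $0$ on all curves of this fiber. Then its Chern class
  vanishes near the fiber over a general point of $C_2$, so the divisor
  gives the zero section of $\cH|_{C_2}$. Hence the fiber over $\eta$
  contains at least $\delta_C$ curves. Their closures have codimension $2$
  in $Y'$. Applying (1) to them and to the pullback of $B$, we obtain
  $\delta_C$ distinct adapted valuations with center $C_2$. Since
  $\cO_{Y,\eta}$ and $\cO_{Y_2,\eta}$ have the same completion, their
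  restrictions to $\bC(Y)$ are still distinct.
\end{proof}

Call an irreducible $V\subset Y$ of codimension $2$ \defn{ordinary} if it is
not the center of a divisor with $A\le1$. Then $Y$ is smooth at the generic
point of $V$, because terminal singularities are smooth in codimension $2$,
and $\sum b_j\mult_VS_j<1$. So at most one $S_j\supset V$ has $b_j\ge1/2$.
If there is one, say $S_1$, then it is smooth at the generic point of $V$.
Let $v_k$ be the valuation with weights $(k,1)$ in parameters $(x,z)$ at
that point, where $S_1=\{x=0\}$. Then
\begin{equation}\label{eq:vk}
  A(v_k)=1+kA(S_1)-\sum_{j\ne1}b_j\,v_k(S_j),\qquad v_k(S_j)\ge r_j(V).
\end{equation}

\begin{lemma}\label{lem:nonnegative}
  If $(X,D)$ is klt with coefficients in $M$, then $d^\pm(X,D)\ge0$.
\end{lemma}
\begin{proof}
  Let $(Y,B=\sum b_jS_j)$ be a terminalization, with all $b_j>0$, and put
  $a_j=1-b_j$. Use the chart $U=Y\setminus(\Sing Y\cup\Sing\Supp B)$ with
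  $G_j=S_j\cap U$. Let $V$ run over the components of $Y\setminus U$ of
  codimension $2$. They are ordinary and lie in $\Supp B$. Put
  $\kappa=w(2)$, which is $0$ for $w^-$ and $1$ for $w^+$.

  We have $\beta_{n-1}(U\setminus G)=\rho(X,D)-\#\{S_j\}$. The nonstandard
  valuations $\ord_{S_j}$ and $2\ord_{S_j}$ have weights at least $w(1)$ and
  $w(2)$. Together with the third term of Definition~\ref{def:difficulty},
  they therefore give a nonnegative number. Also
  $$\beta_{n-2}(U\setminus G)=\beta_{n-2}(Y)-\#\{V\}-\sum\beta_{n-2}(G_j).$$
  By \eqref{eq:branches},
  $$d(X,D)\ge\kappa\,\beta_{n-2}(Y)
  +\sum_j\big(\overline w(a_j)-\kappa\big)\beta_{n-2}(\wS_j)
  +\sum_V\lambda_V+\sigma,$$
  where $\sigma$ is the total weight of the valuations with center of
  codimension $3$, and
  $$\lambda_V=\sum_{v\text{ with center }V}w(A(v))-\kappa
  -\sum_jr_j(V)\big(\overline w(a_j)-\kappa\big).$$
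  The terms containing $\beta_{n-2}(\wS_j)$ are nonnegative by
  Lemma~\ref{lem:normal}.

  A summand $w(1+ka_j)$ of $\overline w(a_j)$ with $k\ge2$ is nonzero only
  if $b_j\ge1/2$. By \eqref{eq:vk}, it is then paid for by $v_k$. The
  valuation $\ord_V$ is still available, so with
  $\varphi(b)=w(2-b)-\kappa$ we have
  $$\lambda_V\ge\varphi\Big(\sum r_j(V)b_j\Big)-\sum r_j(V)\varphi(b_j).$$
  Lemma~\ref{lem:adapted}(2), with all $k_j=1$, gives $\delta_C$ valuations
  with center $C$ and $A\le2$. They have $A<2$ if $C\subset\Supp B$.

  \emph{Case 1: $w=w^+$.} Here $\varphi(b)=\#(M\cap[0,b])-1$. This is
  superadditive by \eqref{eq:sumset}, so $\lambda_V\ge0$. Hence
  $d^+\ge\beta_{n-2}(Y)+\sum_C\delta_C$, which is nonnegative by
  Lemma~\ref{lem:topology}.

  \emph{Case 2: $w=w^-$.} Here $\varphi(b)=\#(M\cap[0,b))$. By
  \eqref{eq:sumset}, $\varphi(b+b')\ge\varphi(b)+\varphi(b')-1$. If
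  $b'\in M$, then the $-1$ can be omitted, because $M\cap[0,b+b')$ contains
  the disjoint sets $M\cap[0,b')$ and $b'+(M\cap[0,b))$. Let $S$ be the
  union of the $S_j$ with $b_j\notin M$. These divisors are exceptional over
  $X$. We get $\lambda_V\ge0$ for $V\not\subset S$, and
  $\lambda_V\ge1-\sum_{S_j\subset S}r_j(V)$ for $V\subset S$. Since
  $\overline w(a_j)\ge1$, formula \eqref{eq:branches} and
  Lemma~\ref{lem:topology} give
  $d^-\ge\beta_{n-2}(S)+\sum_{C\subset S}\delta_C\ge0$.
\end{proof}

Now consider a step $(X,D)\dra(X',D')$ in \eqref{eq:seq}. For a valuation
$v$ and a prime divisor $F$ over $X$, define the nonnegative integers
$$\Delta(v)=w(A(v))-w(A'(v)),\qquad
\theta(F)=\overline w(A(F))-\overline w(A'(F)).$$
Say that $F$ is \defn{crossing} if $\theta(F)>0$. On a common chart $(U,G)$
for the two pairs, every crossing divisor is a component of $G$, since it
has $A\le1$ and $A\ne A'$. So $\theta=\sum_F\theta(F)$ is finite, and
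\begin{equation}\label{eq:flux}
  d(X,D)-d(X',D')=\sum_{v\ \mathrm{nonstandard}}\Delta(v)
  +\sum_j\theta(G_j)\,\beta_{n-2}(G_j).
\end{equation}
The only standard valuations with $\Delta>0$ are echos on crossing divisors.
We write $\theta^\pm$ when the weight has to be specified.

\begin{lemma}\label{lem:strict}
  If $\theta^-=\theta^+=0$ and the step is not an isomorphism in
  codimension~2, then $d^-+d^+$ drops by at least $1$.
\end{lemma}
\begin{proof}
  By \eqref{eq:flux}, each difficulty drops by the sum of $\Delta(v)$ over
  all valuations. Suppose that $L$ contains a subvariety $V$ of codimension
  $2$ in $X$. Near the generic point of $V$ the variety $X$ is
  $\bQ$-factorial, so Lemma~\ref{lem:adapted}(1), with all $k_j=1$, gives
  $v$ with center $V$ and $2-A(v)\in M$. As $A'(v)>A(v)$, the weight $w^+$
  of $v$ drops. If $L'$ contains such a subvariety, we get in the same way a
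  valuation with $2-A'(v)\in M$ and $A(v)<A'(v)$, and its weight $w^-$
  drops.
\end{proof}

When $\theta>0$, the last sum in \eqref{eq:flux} has no evident lower bound.
The next theorem shows that the first sum makes up for nearly all of it.

\begin{theorem}\label{thm:monotone}
  For every step and for either weight,
  $$d(X',D')\le d(X,D)+3\,\rho(X,D)\,\theta.$$
\end{theorem}
\begin{proof}
  Let $Y\to X$ be a $\bQ$-factorial model which extracts exactly the
  crossing divisors that are exceptional over $X$. Write the crepant
  pullback of $D$ as $\sum b_jS_j$, where $S_1,\dots,S_t$ are all the
  crossing divisors. For $j>t$, the divisor $S_j$ comes from a component of
  $D$, and so $b_j\in M$. This is the reason for our choice of $Y$. Put
  $S=S_1\cup\dots\cup S_t$ and $\theta_j=\theta(S_j)$. By
  Lemma~\ref{lem:step}(1), the divisor $S$ is exceptional over the base $T$
  of the step.

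  For $j\le t$, let $G_j$ be the component of $G$ corresponding to $S_j$.
  Remove from $U$ a proper closed subset of each of these $G_j$, so that
  $U\dra Y$ becomes an open immersion near $G_j$ which maps $G_j$ into
  $S_j\setminus\Sing S$. Let $V$ run over the $(n-2)$-dimensional components
  of $S\setminus\bigcup_{j\le t}G_j$. If a valuation has $\Delta>0$, and its
  center on $Y$ is one of the $V$ or has codimension $3$, then it is
  nonstandard.

  For $u'\le u$, let $P(u',u)$ be $M\cap[u',u)$ if $w=w^-$, and
  $M\cap(u',u]$ if $w=w^+$. Then $w(2-u)-w(2-u')=\#P(u',u)$. For $j\le t$
  put
  $$P_{j,k}=P\big(1-kA'(S_j),\,1-kA(S_j)\big),\qquad\text{so that}\quad
  \theta_j=\sum_{k\ge1}\#P_{j,k}.$$
  If $P_{j,k}\ne\emptyset$, then $1-kA(S_j)\ge0$. For $k\ge2$ this forces
  $b_j\ge1/2$.

  For $j\le t$ choose any $k_j$ with $P_{j,k_j}\ne\emptyset$, and for $j>t$
  put $k_j=1$. Let $v$ be an adapted valuation with center in $S$. By the
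  definition of adapted and by Lemma~\ref{lem:step}(3),
  \begin{align*}
    2-A(v)&=\sum_{j\le t}m_j\big(1-k_jA(S_j)\big)+\mu,\\
    2-A'(v)&\le\sum_{j\le t}m_j\big(1-k_jA'(S_j)\big)+\mu,
  \end{align*}
  where $\mu=\sum_{j>t}m_jb_j\in M$. Form the sum of the sets $P_{j,k_j}$,
  each taken $m_j$ times; there is at least one summand. Its translate by
  $\mu$ is contained in $P(2-A'(v),2-A(v))$. So \eqref{eq:sumset} gives
  \begin{equation}\label{eq:drop}
    \Delta(v)\ge1+\sum_{j\le t}m_j\big(\#P_{j,k_j}-1\big).
  \end{equation}
  In particular, by Lemma~\ref{lem:adapted}(2), the valuations with center
  of codimension $3$ contribute at least $\sum_{C\subset S}\delta_C$ to
  \eqref{eq:flux}.

  Let $\Delta_V$ be the sum of $\Delta(v)$ over the valuations with center
  $V$. We claim that
  \begin{equation}\label{eq:claim}
    \Delta_V\ge1+\sum_{j\le t}r_j(V)(\theta_j-1)-
    \begin{cases}0&\text{if $V$ is ordinary,}\\
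      3\theta&\text{otherwise.}\end{cases}
  \end{equation}

  \emph{Case 1: every crossing $S_j\supset V$ has $b_j<1/2$.} For these $j$
  we have $k_j=1$ and $\theta_j=\#P_{j,1}$. Apply \eqref{eq:drop} to the
  valuation of Lemma~\ref{lem:adapted}(1).

  \emph{Case 2: $V$ is ordinary and lies on a crossing divisor, say $S_1$,
  with $b_1\ge1/2$.} Then $r_1(V)=1$. All other $S_j\supset V$ have
  $b_j<1/2$, hence $k_j=1$, and $\theta_j=\#P_{j,1}$ if $j\le t$. For every
  $k$ with $P_{1,k}\ne\emptyset$, the valuation $v_k$ of \eqref{eq:vk} is
  adapted for the choice $k_1=k$, with $m_1=1$. By \eqref{eq:drop},
  $$\Delta(v_k)\ge\#P_{1,k}+\sum_{1<j\le t}r_j(V)(\theta_j-1).$$
  Summing over these $k$ gives the claim.

  \emph{Case 3: $V$ is not ordinary.} Lemma~\ref{lem:adapted}(1), with all
  $k_j=1$, shows that $\sum r_j(V)b_j<2$. So $r_j(V)\le3$ whenever
  $b_j\ge1/2$. Arguing as in Case~1, we fall short by
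  $\sum_{j\le t} r_j(V)(\theta_j-\#P_{j,k_j})$. Only the indices with
  $b_j\ge1/2$ contribute to this sum, so it is at most $3\theta$.

  This proves \eqref{eq:claim}. A subvariety $V$ which is not ordinary is
  the center of an exceptional divisor with $A\le1$, so there are at most
  $\rho=\rho(X,D)$ of them. Now substitute \eqref{eq:branches} and
  \eqref{eq:claim} into \eqref{eq:flux}. The terms $r_j(V)\theta_j$ cancel,
  and we obtain
  \begin{align*}
    d(X,D)-d(X',D')
    &\ge\sum_{j\le t}\theta_j\,\beta_{n-2}(\wS_j)
      +\sum_V\Big(1-\sum_{j\le t}r_j(V)\Big)
      +\sum_{C\subset S}\delta_C-3\rho\theta\\
    &\ge\beta_{n-2}(S)+\sum_{C\subset S}\delta_C-3\rho\theta
    \ \ge\ -3\rho\theta.
  \end{align*}
  The second inequality uses $\theta_j\ge1$ and Lemma~\ref{lem:normal}. The
  third is Lemma~\ref{lem:topology} for $Y\to T$.
\end{proof}

\section{Termination with a bound}
\label{sec:termination}

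Fix a log resolution $W\to X$ of the first pair $(X,D)$ of \eqref{eq:seq}.
Let $E$ be the union of the exceptional divisors and the birational
transform of $\Supp D$. Put
$$\tau=\beta_{n-2}(W)+\sum_R\big(1+\beta_{\dim R-1}(R)\big),\qquad
\Lambda=\tau\epsilon^{-n},$$
where $R$ runs over $W$ and the closed strata of $E$. All the $\beta$'s here
are nonnegative, by purity. If $X$ is projective we may take $Z$ to be a
point, and then by Poincar\'e duality $\tau$ is at most the number given in
the introduction.

\begin{lemma}\label{lem:size}
  At most $\Lambda$ monomial valuations of $(W,E)$ have $A\le1$. Moreover,
  $\rho(X,D)\le\Lambda$ and $d^\pm(X,D)\le3\ell\Lambda$.
\end{lemma}
\begin{proof}
  Let $s$ be the number of strata of $E$. On a stratum of codimension $c$,
  at most $(x/\epsilon)^c/c!$ monomial valuations have $A\le x$. This is at
  most $\epsilon^{-n}$ for $x=1$, and at most $2\epsilon^{-n}$ for $x=2$.
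  The first claim follows. By \eqref{eq:snc}, a divisor with $A\le1$ is
  either monomial or a divisor of $W\setminus E$. So
  $\rho(X,D)\le\beta_{n-1}(W)+s\epsilon^{-n}\le\Lambda$.

  Blow up strata repeatedly until all monomial divisors with $A\le1$ appear.
  Let $(W',E')$ be the result, and use the chart $U=W'\setminus\Sing E'$,
  $G=E'\cap U$. If two components of $E'$ meet, then their log discrepancies
  add up to more than $1$. Hence, as in Lemma~\ref{lem:well-defined}, every
  nonstandard valuation with $A\le2$ is monomial. The first term of
  Definition~\ref{def:difficulty} is therefore at most
  $2\ell s\epsilon^{-n}$.

  Each $G_j$ is a Zariski locally trivial torus bundle over a dense open
  subset of a stratum $R$, so $\beta_{n-2}(G_j)\le\beta_{\dim R-1}(R)$. The
  nonzero summands of $\overline w(A(G_j))$ correspond to monomial
  valuations $k\ord_{G_j}$ with $A\le1$. So the second term is at most
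  $\ell\epsilon^{-n}\sum_{R\ne W}\beta_{\dim R-1}(R)$.

  Finally, $U\setminus G=W\setminus E$. The third term is at most
  $2\ell\beta_{n-1}(W)$. By inclusion and exclusion, the fourth is at most
  $\beta_{n-2}(W)+s$. The four bounds add up to at most $3\ell\Lambda$.
\end{proof}

\begin{theorem}\label{thm:main}
  In a sequence \eqref{eq:seq}, at most $18\,\ell\,\tau^2\epsilon^{-2n}$
  steps fail to be isomorphisms in codimension~2. If $n\le4$, then the
  sequence contains at most $18\,\ell\,\tau^2\epsilon^{-2n}$ steps
  altogether.
\end{theorem}
\begin{proof}
  We may assume that the sequence is finite. Let $\Theta$ be the sum of
  $\theta^-+\theta^+$ over all its steps, and let $A$ denote the log
  discrepancy for the first pair. Log discrepancies never decrease along the
  sequence, so a divisor $F$ contributes at most
  $\overline w^-(A(F))+\overline w^+(A(F))$ to $\Theta$. This is zero if
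  $A(F)>1$. The divisors with $A(F)<1$ are monomial, and by
  Lemma~\ref{lem:size} they contribute at most $2\ell\Lambda$ together. A
  divisor with $A(F)=1$ contributes $1$ if its log discrepancy ever rises,
  and $0$ otherwise. Each such rise lowers $\rho$, so there are at most
  $\Lambda$ of them. Thus $\Theta\le3\ell\Lambda$.

  At most $\Theta$ steps have $\theta^-+\theta^+>0$. Let $N_0$ be the number
  of the remaining steps which are not isomorphisms in codimension $2$.
  Crepant maps preserve $d^\pm$, and $\rho\le\Lambda$ throughout. Apply
  Lemma~\ref{lem:strict} to these $N_0$ steps, Theorem~\ref{thm:monotone} to
  all other steps, and Lemma~\ref{lem:nonnegative} to the last pair. This
  gives
  $$0\le d^-(X,D)+d^+(X,D)-N_0+3\Lambda\Theta .$$
  Since $\Lambda\ge1$, we conclude that
  $$N_0+\Theta\le6\ell\Lambda+(3\Lambda+1)\,3\ell\Lambda
  \le18\,\ell\Lambda^2 .$$
  The second statement follows from the first and Lemma~\ref{lem:step}(2).
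\end{proof}

\section{Further consequences}
\label{sec:consequences}

We first state the result in the setting of \cite[Theorem~3.2]{AHK}.

\begin{corollary}
  Let $(X,D)$ be a 4-dimensional klt pair, projective over $Z$, where $D$ is
  an $\bR$-divisor. There is an integer $N$ such that every sequence of
  flips, divisorial contractions and flops over $Z$ starting from $(X,D)$
  contains at most $N$ flips and divisorial contractions. If $r(K_X+D)$ is
  Cartier, one may take $N=36\,r^9\tau^2$.
\end{corollary}
\begin{proof}
  Let $M$ be generated by the coefficients of $D$. In the second case
  $M\subset\frac1r\bZ$, so $\ell\le2r$, and we may take $\epsilon=1/r$.
\end{proof}

Because the bound is topological, it is uniform in families.

\begin{corollary}
  Let $\mathcal P$ be a log bounded set of projective klt fourfold pairs,
  with coefficients in a fixed finite set and with all log discrepancies at
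  least $\epsilon>0$. Then one integer bounds the number of steps of every
  Minimal Model Program, with flops allowed, for every member of
  $\mathcal P$.
\end{corollary}
\begin{proof}
  Stratify the base of a family containing all the $(X,\Supp D)$, so that
  over each stratum there is a simultaneous log resolution. The Betti
  numbers of these resolutions and of their strata are bounded, and hence so
  is $\tau$.
\end{proof}

\begin{corollary}\label{cor:five}
  For $n=5$, all but at most $18\,\ell\,\tau^2\epsilon^{-10}$ steps of a
  sequence \eqref{eq:seq} are small and have $\dim L=\dim L'=2$.
\end{corollary}
\begin{proof}
  By Theorem~\ref{thm:main}, the remaining steps have $\dim L\le2$ and
  $\dim L'\le2$. Lemma~\ref{lem:step}(2) forces equality.
\end{proof}

\begin{remark}
  One would like the second statement of Theorem~\ref{thm:main}, with some
  bound, in every dimension. That would contain the termination conjecture
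  for klt flips, and we have not proved it. The first steps which we cannot
  count are those of Corollary~\ref{cor:five}. At a smooth point of
  codimension $3$ away from the boundary, all log discrepancies are at least
  $3$, while our weights vanish above $2$.
\end{remark}

\end{document}
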